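\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,enumerate}
\newcommand{\ve}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{The Canham--Helfrich energy as the sharp-interface limit of the Peletier--R\"oger model for bilayer membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Peletier--R\"oger energy for lipid bilayers, the sum of a perimeter and a Wasserstein distance, as the thickness of the bilayer tends to zero. Its limit has been known in the plane since 2009 and was conjectured in three dimensions by Lussardi, Peletier and R\"oger. We prove the conjectured compactness and lower bound, in every dimension. Configurations of bounded energy converge to integral varifolds with even multiplicity and square-integrable second fundamental form. At closed $C^2$ surfaces in $\R^3$ the $\Gamma$-limit is the Canham--Helfrich energy with density $\frac14H^2-\frac16K$. Finally, we show that in $\R^3$ the least energy tends to $20\pi/3$ and that optimal configurations converge to a round vesicle. The proof treats the transport direction as a director field anchored to the interface, and two of its steps resemble an argument of Wu et al.\ for nematic droplets.
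\end{abstract}

\section{Introduction}

A lipid molecule has a hydrophilic head and hydrophobic tails. In water such molecules assemble into bilayers, with the tails inside and the heads on both faces. A bilayer is a fluid, but it does not tear easily and it resists bending. On large scales it is described as a surface with the Canham--Helfrich energy \cite{canham,helfrich}, a combination of the squared mean curvature $H^2$ and the Gauss curvature $K$.

There are two ways of relating this energy to a model with positive thickness. Phase-field models contain a diffuse bending term from the start, and their limits are studied in \cite{BM,RS}. Mesoscale models contain only interactions between heads, tails and water, so that both the surface and its stiffness have to emerge in the limit. Peletier and R\"oger \cite{PR} introduced a model of the second kind and proved that in the plane it $\Gamma$-converges to an elastica energy. Minimizers at fixed thickness are studied in \cite{CG,NTV}.

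In three dimensions, Lussardi, Peletier and R\"oger \cite{LPR} bounded the energy from below by an integral over the interface that involves the directions of the optimal transport rays. From this they formally identified the limit density $\frac14H^2-\frac16K$, and they constructed recovery sequences for smooth surfaces. Compactness and the lower limit were left as a conjecture. Lussardi and R\"oger \cite{LR} then treated a simplified functional, in which a regular unit director is given on the whole surface and its bending energy carries no weight. They used the generalized Gauss graphs of \cite{AST}. In the original model the director is defined only on part of the interface, it may be discontinuous, and its energy has a weight that may vanish. As far as we know, the conjecture has remained open.

We prove it in all dimensions $n\ge2$. Two steps of the proof have analogues in the work of Wu, Shi, Han, Zhang, Majumdar and Zhang \cite{W} on nematic droplets. Their order parameter is defined in the whole container and is coupled to the interface by an anchoring energy. They identify the limit of its product with the interface measure by integrating by parts, and they obtain the lower bound by duality against continuous test fields \cite[proof of Claim (III)]{W}. The bilayer admits a similar description. The ray direction, restricted to rays of length comparable to the thickness $\ve$, extends to a director on all of $\R^n$ with Lipschitz constant $O(\ve^{-1})$. The part of the interface where the extension differs from the ray direction has area $O(\ve^2)$, so the extension has bounded elastic energy on the interface. Integration by parts and duality then give the curvature of the limit and the lower bound. For integrality we cut the interface along level sets of the director. This needs only first derivatives, which is why no restriction on the dimension appears.

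The paper is organized as follows. Section \ref{sec:model} defines the model and the limit energy. Section \ref{sec:fixed} contains the estimates at fixed thickness. Section \ref{sec:limit} states and proves the main result, Theorem \ref{main}. Section \ref{sec:opt} determines the optimal shape in three dimensions, and Section \ref{sec:concl} discusses what remains open. A one-dimensional calculation is given in the Appendix.

\section{The mesoscale bilayer model}\label{sec:model}

Fix $n\ge2$ and a total mass $M>0$. The tails occupy a set $E$ and the heads a set $F$, with densities $u=\ve^{-1}\chi_E$ and $v=\ve^{-1}\chi_F$. The admissible set $\mathscr A_\ve$ consists of the pairs $(E,F)$ of disjoint bounded measurable subsets of $\R^n$ such that $E$ has finite perimeter and $|E|=|F|=\ve M$. The energy has two contributions.

\paragraph{(a) Interfacial energy}
Contact of the tails with heads or water is penalized by the perimeter $P(E)=\ve\int|\nabla u|$.

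\paragraph{(b) Bond energy}
The bonds between heads and tails are represented by $\ve^{-2}W_1(E,F)$, where
\[
W_1(E,F)=\min\Big\{\int|x-y|\dd\gamma(x,y):\ \gamma\ge0\text{ has marginals }\chi_E\dd x\text{ and }\chi_F\dd y\Big\}.
\]

For a flat bilayer of optimal thickness $2\ve$, the sum of the two terms is twice the mass. Bending appears at the next order, so the functional of interest is
\begin{equation}\label{Geps}
\G_\ve[E,F]=\frac1{\ve^2}\Big(P(E)+\frac{W_1(E,F)}{\ve^2}-\frac{2|E|}{\ve}\Big).
\end{equation}
We use \eqref{Geps} also for pairs with $|E|=|F|\ne\ve M$.

To describe the limit, define on symmetric $n\times n$ matrices the positive definite quadratic form
\[
q(A)=\tfrac16(\tr A)^2+\tfrac1{12}|A|^2,
\]
where $|A|$ is the Frobenius norm. Let $\mathscr A_0$ be the set of finite measures $\mu=2N\Ha\res R$ with the following properties. The set $R$ is countably $(n-1)$-rectifiable, with a measurable unit normal $\bn$. The function $N$ takes positive integer values. There is a symmetric matrix field $\bS\in L^2(\mu)$ with $\bS\bn=0$ such that
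\begin{equation}\label{curv}
\int\big[(\Id-\bn\otimes\bn)\nabla_x\psi+\bS\nabla_\theta\psi-(\tr\bS)\,\psi\,\bn\big](x,\bn(x))\dd\mu(x)=0
\end{equation}
for every $\psi(x,\theta)\in C^1_c(\R^n\times\R^n)$ that is even in $\theta$. This is Hutchinson's definition of a curvature varifold \cite{Hu}, written in codimension one.

Testing \eqref{curv} with $\eta(x)$ and $\eta(x)\theta_i\theta_j$ shows that $\bS$ is unique once $\bn$ is chosen. It changes sign with $\bn$. On a closed $C^2$ hypersurface with locally constant $N$ it is the shape operator. The varifold has generalized mean curvature vector $-H\bn$, where $H=\tr\bS$. We set
\begin{equation}\label{G0}
\G_0[\mu]=\int q(\bS)\dd\mu .
\end{equation}
For $n=3$ we have $|\bS|^2=H^2-2K$, with $K$ the product of the principal curvatures, and hence $q(\bS)=\frac14H^2-\frac16K$.

\section{Estimates at fixed thickness}\label{sec:fixed}

In this section $E$ is a bounded open polyhedron with outer normal $\nu$. Thus $\pt E$ is the union of finitely many disjoint relatively open flat \emph{faces} and of finitely many simplices of dimension at most $n-2$, the \emph{edges}. Near each point of a face, $E$ coincides with a half-space. The set $F$ is bounded and disjoint from $E$, and $|F|=|E|$. We call $(E,F)$ a \emph{polyhedral pair}. The general case is reduced to this one in Section \ref{sec:limit}.

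\subsection{Decomposition along transport rays}

By Kantorovich duality \cite[Ch.~1]{Vi}, there are an optimal plan $\gamma$ and a $1$-Lipschitz function $\phi$ on $\R^n$ such that
\[
\phi(y)-\phi(x)=|y-x|\quad\text{for $\gamma$-a.e. }(x,y).
\]
For $\delta>0$ let $Z_\delta$ be the closed set of points $p$ for which some unit vector $\theta$ satisfies $\phi(p\pm\delta\theta)=\phi(p)\pm\delta$. Put $Z=\bigcup_{\delta>0}Z_\delta$. The next two lemmas are versions of standard facts about transport rays \cite{CFM,EG}.

\begin{lemma}\label{lip}
At each $p\in Z_\delta$ the function $\phi$ is differentiable, and $\theta=\theta(p)=\nabla\phi(p)$. Moreover,
\[
|\theta(p)-\theta(p')|\le 3\delta^{-1}|p-p'|\qquad\text{for }p,p'\in Z_\delta .
\]
\end{lemma}

\begin{proof}
For every $h\in\R^n$,
\[
\phi(p)+\delta-|h-\delta\theta|\le\phi(p+h)\le\phi(p)-\delta+|h+\delta\theta| .
\]
Since $|h\pm\delta\theta|\le\delta\pm\theta\cdot h+|h|^2/(2\delta)$, we obtain
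\begin{equation}\label{taylor}
|\phi(p+h)-\phi(p)-\theta(p)\cdot h|\le|h|^2/(2\delta).
\end{equation}
This proves the first assertion. Let $h=p'-p$. Apply \eqref{taylor} at $p$ with the increments $h$ and $h+w$, and at $p'$ with the increment $w$. This gives
\[
|(\theta(p')-\theta(p))\cdot w|\le(|h|^2+|w|^2+|h+w|^2)/(2\delta).
\]
Maximizing over $|w|=|h|$ proves the second assertion.
\end{proof}

For $p\in Z$, the set $\I(p)=\{t:\phi(p+t\theta(p))=\phi(p)+t\}$ is a closed interval with $0$ in its interior. If $t$ is an interior point of $\I(p)$, then $p+t\theta(p)$ lies in $Z$ and has the same direction $\theta(p)$. For a face $\Gamma$ we define
\[
\Gamma^+=\{p\in\Gamma\cap Z:\theta(p)\cdot\nu>0\},\qquad c(p)=\theta(p)\cdot\nu\quad(p\in\Gamma^+).
\]
Let $\Gamma_*$ be the union of the sets $\Gamma^+$. It is the set of points at which a ray leaves $E$ through a face.

\begin{lemma}\label{hess}
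At $\Ha$-a.e.\ $p\in\Gamma^+$, the map $\theta|_{\Gamma\cap Z}$ is approximately differentiable. Its differential is the restriction to $\nu^\perp$ of a symmetric matrix $A=A(p)$ with $A\theta=0$. The matrix $\Id+tA$ is positive definite for all $t$ in the interior of $\I(p)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lip}, \eqref{taylor} and Whitney's extension theorem \cite[Ch.~VI, Thm.~4]{St}, there is a $C^{1,1}$ function $\phi_\delta$ with $\phi_\delta=\phi$ and $\nabla\phi_\delta=\theta$ on $\overline\Gamma\cap Z_\delta$. For a.e.\ $p\in\Gamma^+$ there is $\delta\in\{1,\frac12,\frac13,\dots\}$ such that $\Gamma\cap Z_\delta$ has density one in $\Gamma$ at $p$ and $(\nabla\phi_\delta)|_\Gamma$ is differentiable at $p$.

Since $\R^n=\nu^\perp\oplus\R\theta$, we may define $A$ to be this differential on $\nu^\perp$ and zero on $\theta$. Its range lies in $\theta^\perp$ because $|\theta|=1$ on $Z$. The form $h'\cdot Ah$ on $\nu^\perp$ is the Hessian of $\phi_\delta|_\Gamma$, so it is symmetric. These two facts show that $A$ is symmetric.

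Let $\pi$ be the orthogonal projection onto $\theta^\perp$, and let $0<t\in\I(p)$. For $h\in\nu^\perp$ with $p+h\in\Gamma\cap Z_\delta$,
\begin{align*}
\theta\cdot h+\tfrac12h\cdot Ah+o(|h|^2)&=\phi(p+h)-\phi(p)\\
&\ge t-|h-t\theta|=\theta\cdot h-\frac{|\pi h|^2}{2t}+o(|h|^2).
\end{align*}
By the density property, $\pi h\cdot A\pi h\ge-|\pi h|^2/t$ for all $h\in\nu^\perp$. As $\pi$ maps $\nu^\perp$ onto $\theta^\perp$, this means $\Id+tA\ge0$. For negative $t\in\I(p)$ we use $\phi(p+h)-\phi(p)\le t+|h-t\theta|$ in the same way. The eigenvalues of $\Id+tA$ are affine in $t$ and equal to $1$ at $t=0$, so they are positive in the interior of $\I(p)$.
\end{proof}

For $p\in\Gamma_*$, let $(-a(p),0)$ be the largest interval of this form in $\I(p)$ on which $p+t\theta(p)\in E$. Set
\[
J(p,t)=\det(\Id+tA(p)),\qquad m(p)=\int_{-a(p)}^0J(p,t)\dd t,\qquad z(p)=\frac{m(p)}\ve .
\]
On $\pt E\setminus\Gamma_*$ we set $c=z=0$ and $A=0$. For $n=2$ and $n=3$, inequality \eqref{rayest} below is a form of the basic estimates of \cite{PR} and \cite{LPR}. We give a complete proof for all $n$.

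\begin{proposition}\label{rays}
For a.e.\ $p\in\Gamma_*$ there is $b(p)>0$ with $[-a(p),b(p)]\subset\I(p)$ and $\int_0^{b(p)}J\dd t=m(p)$. For every bounded Borel function $g$,
\begin{equation}\label{vol}
\int_Eg\dd x=\int_{\Gamma_*}c\int_{-a}^0g(p+t\theta)J\dd t\dd\Ha(p).
\end{equation}
Moreover,
\begin{gather}
W_1(E,F)\ge\int_{\Gamma_*}c\int_{-a}^b|t|J\dd t\dd\Ha,\label{cost}\\
\G_\ve[E,F]\ge\int_{\pt E}\Big[\frac{1-c}{\ve^2}+\frac{c(z-1)^2}{\ve^2}+cz^4q(A)\Big]\dd\Ha .\label{rayest}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1. Coordinates.}
Let $\Psi(p,t)=p+t\theta(p)$. This map is locally Lipschitz on each set $Z_\delta\times\R$. Fix a face $\Gamma$ and put
\[
D_\Gamma=\{(p,t):p\in\Gamma^+,\ t\in\operatorname{int}\I(p)\}.
\]
The point $\Psi(p,t)$ determines $\theta(p)$, and the line through it in this direction meets $\Gamma$ only once. Hence $\Psi$ is injective on $D_\Gamma$.

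The approximate differential of $\Psi$ is $(h,s)\mapsto(\Id+tA)(h+s\theta)$, so its Jacobian is $cJ$. By the area formula, Lebesgue measure on $\Psi(D_\Gamma)$ is the image of $cJ\dd t\dd\Ha(p)$. Also, $\Psi$ maps null subsets of $\Gamma^+\times\R$ to null sets. This applies in particular to the sets $\{t\in\pt\I(p)\}$ and $\{t=-a(p)\}$.

\textbf{Step 2. A partition of $E$.}
Let $E_\Gamma=\{\Psi(p,t):p\in\Gamma^+,\ -a(p)<t<0\}\subset E$. If $x=\Psi(p,t)$ is such a point, then $p$ is the first point of $\pt E$ on the half-line from $x$ in the direction $\theta(x)$. So the sets $E_\Gamma$ are pairwise disjoint.

For $\gamma$-a.e.\ $(x,y)$ we have $x\in E$ and $y\notin\overline E$, and $x$ lies in none of the hyperplanes spanned by the faces. Let $p$ be the first point of $\pt E$ on the segment from $x$ to $y$. It is an interior point of the segment, so $p\in Z$ and $\theta(p)=(y-x)/|y-x|$. If $p$ lies on an edge, then $x$ lies in $\Psi((\text{edges}\cap Z)\times\R)$, which is a null set. Otherwise the segment leaves $E$ transversally at $p$, and $p\in\Gamma^+$ for some face $\Gamma$.

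After discarding the null sets of Step 1, we therefore have $x\in E_\Gamma$ and $y=\Psi(p,t')$, with the same $p$, with $(p,t')\in D_\Gamma$ and with $t'>0$. In particular the sets $E_\Gamma$ cover almost all of $E$, and \eqref{vol} follows.

\textbf{Step 3. The cost.}
Let $\gamma_\Gamma$ be the restriction of $\gamma$ to $E_\Gamma\times\R^n$. Its second marginal has a density $0\le\rho\le1$ and is concentrated on $\Psi(D_\Gamma\cap\{t>0\})$. The plan $\gamma_\Gamma$ preserves the coordinate $p$, so its two marginals have the same image on $\Gamma^+$. By Step 1,
\[
\int_{\I(p)\cap(0,\infty)}\rho(\Psi(p,t))J\dd t=m(p)\qquad\text{for a.e. }p\in\Gamma^+ .
\]
Hence $b(p)$ exists. It is finite, because $J\ge1$ for $t>0$ when $\I(p)$ is unbounded above. Since $\rho\le1$ and $t$ is increasing,
\[
\int_{\I(p)\cap(0,\infty)}t\,\rho J\dd t\ge\int_0^btJ\dd t .
\]
For $\gamma_\Gamma$-a.e.\ $(x,y)$, the distance $|x-y|$ is the sum of the absolute values of the $t$-coordinates of $x$ and $y$. Integrating and summing over the faces gives \eqref{cost}.

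By Lemma \ref{oned} in the Appendix, $\int_{-a}^b|t|J\dd t\ge m^2+q(A)m^4$. By \eqref{vol}, $|E|/\ve=\int cz\dd\Ha$. Therefore
\[
\ve^2\G_\ve[E,F]\ge\int_{\pt E}\big[1+cz^2-2cz+\ve^2cz^4q(A)\big]\dd\Ha,
\]
which is \eqref{rayest}.
\end{proof}

\subsection{Extension of the director}

The first term in \eqref{rayest} anchors $\theta$ to the normal, and the last is a weighted elastic energy. We now remove the weight and replace $\theta$ by a field defined everywhere. We write $\nabla^\tau$ for the tangential gradient on $\pt E$.

\begin{proposition}\label{director}
Let $\G_\ve[E,F]\le\Lambda$. There are a Lipschitz map $\Theta:\R^n\to\overline B_1$ and a symmetric matrix field $\tilde A$ on $\pt E$ with $\tilde A\Theta=0$ such that
\begin{gather}
\int_{\pt E}q(\tilde A)\dd\Ha\le\G_\ve[E,F],\label{e1}\\
\int_{\pt E}\Big(\frac{|\Theta-\nu|^2}{\ve^2}+|B|^2+\frac{|B-\tilde A|}{\ve}\Big)\dd\Ha\le C(n)\Lambda .\label{e2}
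\end{gather}
Here $B_{ij}=\nabla^\tau_j\Theta_i$.
\end{proposition}

\begin{proof}
Define the good set
\[
G=\{p\in\Gamma_*:\ c\ge\tfrac12,\ z\ge\tfrac12,\ \ve|A|\le1\}.
\]
Apply Chebyshev's inequality to the three terms of \eqref{rayest} in turn. This gives
\begin{equation}\label{bad}
\Ha(\pt E\setminus G)\le C\ve^2\Lambda .
\end{equation}
For $p\in G$ and $|t|\le\ve$ we have $J\le2^{n-1}$. Since $m\ge\ve/2$, both $a$ and $b$ are at least $\delta=2^{-n}\ve$. Thus $G\subset Z_\delta$ up to a null set.

By Lemma \ref{lip} and Kirszbraun's theorem, $\theta|_{Z_\delta}$ extends to a map on $\R^n$ with Lipschitz constant $3/\delta$. Let $\Theta$ be this extension followed by the nearest-point projection onto $\overline B_1$. Put $\tilde A=c^{1/2}z^2A$ on $G$ and $\tilde A=0$ elsewhere. Then $\tilde A\Theta=0$, and \eqref{e1} follows from \eqref{rayest}.

On $\pt E\setminus G$ the integrand in \eqref{e2} is at most $C\ve^{-2}$, so \eqref{bad} bounds the contribution of this set. Almost everywhere on $G$ we have $\Theta=\theta$ and $B=A(\Id-\nu\otimes\nu)$. Hence, on $G$,
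\begin{gather*}
|\Theta-\nu|^2=2(1-c),\qquad |B|\le|A|\le C|\tilde A|,\qquad |B-A|=|A(\nu-\theta)|\le C|\tilde A||\Theta-\nu|,\\
|A-\tilde A|=|\tilde A|\,|c^{-1/2}z^{-2}-1|\le C|\tilde A|\,(1-c+|z-1|).
\end{gather*}
Now \eqref{e2} follows from \eqref{rayest} and the Cauchy--Schwarz inequality.
\end{proof}

Because $\Theta$ is defined in the ambient space, we can integrate by parts against the interface measure, as in \cite{W}. No regularity of the normal is needed.

\begin{lemma}\label{ibp}
For every Lipschitz function $g$ on $\R^n$ and all $i,j$,
\[
\int_{\pt E}(\nu_i\nabla^\tau_jg-\nu_j\nabla^\tau_ig)\dd\Ha=0 .
\]
\end{lemma}

\begin{proof}
For smooth $g$ the integrand equals $\nu_i\pt_jg-\nu_j\pt_ig$, so the integral equals $\int_E(\pt_i\pt_jg-\pt_j\pt_ig)\dd x=0$. In general, the mollifications of $g$ converge uniformly and have bounded gradients. Their tangential gradients therefore converge weakly-$*$ on each face.
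\end{proof}

\section{Sharp-interface limit}\label{sec:limit}

Weak-$*$ convergence of measures is understood in duality with $C_c(\R^n)$. The main result of the paper is the following.

\begin{theorem}\label{main}
Let $n\ge2$ and $M>0$.
\begin{enumerate}[\rm(i)]
\item Let $\ve\to0$ along a sequence, and let $(E_\ve,F_\ve)\in\mathscr A_\ve$ have bounded energy $\G_\ve$. Then, along a subsequence, $\ve^{-1}\chi_{E_\ve}$ and $\ve^{-1}\chi_{F_\ve}$ converge weakly-$*$ to the same measure. Every such limit $\mu$ belongs to $\mathscr A_0$, and along the subsequence
\[
\liminf_{\ve\to0}\G_\ve[E_\ve,F_\ve]\ge\G_0[\mu].
\]
\item Let $\mu=2N\Ha\res\Sigma$ have mass $M$, where $\Sigma$ is a compact embedded $C^2$ hypersurface without boundary and $N$ is a locally constant positive integer. Then there are $(E_\ve,F_\ve)\in\mathscr A_\ve$ such that $\ve^{-1}\chi_{E_\ve}$ and $\ve^{-1}\chi_{F_\ve}$ converge weakly-$*$ to $\mu$ and $\G_\ve[E_\ve,F_\ve]\to\G_0[\mu]$.
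\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) assumes nothing about the shape or topology of $E_\ve$, or about the regularity of the limit. Mass may escape to infinity, but $\mu(\R^n)=M$ if the sets remain in a fixed ball. For $n=3$, the theorem shows that the $\Gamma$-limit at a closed $C^2$ surface $\Sigma$ with $N=1$ is
\[
2\int_\Sigma\Big(\frac14H^2-\frac16K\Big)\dd\mathcal H^2 .
\]
The factor $2$ counts the two monolayers. For smooth surfaces in $\R^3$, the construction in part (ii) is due to \cite{LPR}.
\end{remark}

\subsection{Proof by $\Gamma$-convergence}\label{sec:plan}

We first reduce part (i) to polyhedral pairs. Fix $\ve$ and $(E,F)\in\mathscr A_\ve$. There are uniformly bounded open polyhedra $E_j$ with $|E_j\triangle E|\to0$ and $P(E_j)\to P(E)$; see \cite[Ch.~13]{Ma}. By adding a small set to $F\setminus E_j$, or removing one from it, we get uniformly bounded sets $F_j$ disjoint from $E_j$, with $|F_j|=|E_j|$ and $|F_j\triangle F|\to0$. Then $W_1(E_j,F_j)\to W_1(E,F)$ by Kantorovich duality. We choose $j$ so large that $\G_\ve$ changes by at most $\ve$ and the two densities change by at most $\ve$ in $L^1$.

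We may therefore assume that $(E_\ve,F_\ve)$ are polyhedral pairs with $|E_\ve|/\ve\to M$ and $\G_\ve[E_\ve,F_\ve]\le\Lambda$. From now on $C$ may depend on $n$, $M$ and $\Lambda$. By \eqref{Geps},
\begin{equation}\label{apriori}
P(E_\ve)\le C,\qquad W_1(E_\ve,F_\ve)\le C\ve^2 .
\end{equation}
Let $\Theta_\ve$, $B_\ve$ and $\tilde A_\ve$ be given by Proposition \ref{director}. Define finite measures on $\R^n\times\overline B_1$ by
\[
\int\psi\dd V_\ve=\int_{\pt E_\ve}\psi(x,\Theta_\ve)\dd\Ha,\qquad
\int\psi\dd\mathbb A_\ve=\int_{\pt E_\ve}\psi(x,\Theta_\ve)\tilde A_\ve\dd\Ha .
\]
Their masses are bounded by \eqref{apriori} and \eqref{e1}. Starting from any given subsequence, we can pass to a further one along which $\G_\ve[E_\ve,F_\ve]$ converges to its lower limit $L$, and $V_\ve\to V$ and $\mathbb A_\ve\to\mathbb A$ weakly-$*$. Let $\mu$ be the projection of $V$ to $\R^n$. The proof rests on five claims.

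\begin{itemize}
\item Claim (I): $V$ is concentrated on $\R^n\times\mathbb S^{n-1}$, and $P(E_\ve)\to M$. Both $\ve^{-1}\chi_{E_\ve}$ and $\ve^{-1}\chi_{F_\ve}$ converge weakly-$*$ to $\mu$.
\item Claim (II): $\mathbb A=\hat AV$, where $\hat A\in L^2(V)$ is symmetric, $\hat A\theta=0$, and $\int q(\hat A)\dd V\le L$.
\item Claim (III): For every $\psi\in C^1_c(\R^n\times\R^n)$,
\begin{equation}\label{oriented}
\int\big[(\Id-\theta\otimes\theta)\nabla_x\psi+\hat A\nabla_\theta\psi-(\tr\hat A)\,\psi\,\theta\big]\dd V=0 .
\end{equation}
\item Claim (IV): There are a countably rectifiable set $R$ with unit normal $\bn$ and a positive integer-valued function $N$ such that, for all $\psi\in C_c(\R^n\times\R^n)$,
\[
\int\psi\dd V=\int_RN\,[\psi(x,\bn)+\psi(x,-\bn)]\dd\Ha .
\]
\item Claim (V): If $\Sigma$ is a smooth compact embedded hypersurface without boundary and $2\Ha(\Sigma)=M$, there are $(E_\ve,F_\ve)\in\mathscr A_\ve$ whose densities converge to $2\Ha\res\Sigma$ and which satisfy $\limsup\G_\ve[E_\ve,F_\ve]\le\G_0[2\Ha\res\Sigma]$.
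\end{itemize}
Claims (I)--(IV) concern the sequence above and give part (i). Claim (V) gives part (ii).

\subsection{Detailed proof}

We omit the index $\ve$ from the sets and fields.

\begin{proof}[Proof of Claim (I)]
The first assertion follows from $\int|\Theta-\nu|^2\le C\ve^2$. By \eqref{rayest} and \eqref{apriori},
\[
\int_{\pt E}|cz-1|\dd\Ha\le\int_{\pt E}(1-c+c|z-1|)\dd\Ha\le C\ve .
\]
Since $\int cz\dd\Ha=|E|/\ve\to M$, we obtain $P(E)\to M$. Let $g$ be bounded and $1$-Lipschitz. By \eqref{vol} and \eqref{cost},
\[
\Big|\frac1\ve\int_Eg\dd x-\int_{\pt E}g\,cz\dd\Ha\Big|\le\frac{W_1(E,F)}\ve\le C\ve .
\]
Also $\ve^{-1}|\int_Eg-\int_Fg|\le W_1(E,F)/\ve\le C\ve$. Thus both densities have the same limit as $\Ha\res\pt E$, namely $\mu$.
\end{proof}

\begin{proof}[Proof of Claim (II)]
Write $q(\cdot,\cdot)$ for the symmetric bilinear form associated with $q$. Let $Y(x,\theta)$ be a continuous, compactly supported field of symmetric matrices. By \eqref{e1},
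\begin{equation}\label{dual}
\int_{\pt E}\big[2q(\tilde A,Y(x,\Theta))-q(Y(x,\Theta))\big]\dd\Ha\le\G_\ve[E,F].
\end{equation}
Let $\ve\to0$ and optimize over multiples of $Y$. This gives
\[
\Big|\int q(\mathrm d\mathbb A,Y)\Big|^2\le L\int q(Y)\dd V .
\]
By the Riesz representation theorem, $\mathbb A=\hat AV$ with $\hat A$ symmetric and $\int q(\hat A)\dd V\le L$. The relation $\tilde A\Theta=0$ says that the vector measure $\mathbb A_\ve\theta$ vanishes, and this passes to the limit.
\end{proof}

\begin{proof}[Proof of Claim (III)]
The tangential gradient of $x\mapsto\psi(x,\Theta(x))$ is
\[
w=(\Id-\nu\otimes\nu)\nabla_x\psi+B^T\nabla_\theta\psi .
\]
Apply Lemma \ref{ibp} to $g=\psi(x,\Theta)\Theta_i$ and sum over $i$. We get
\[
\int_{\pt E}\big[(\nu\cdot\Theta)\,w+\psi B^T\nu-(\Theta\cdot w+\psi\tr B)\,\nu\big]\dd\Ha=0 .
\]
Here $\nu\cdot\Theta=1+\nu\cdot(\Theta-\nu)$ and $\Theta\cdot w=(\Theta-\nu)\cdot w$. Moreover $B^T\nu=(B-\tilde A)^T\nu+\tilde A(\nu-\Theta)$. Hence the integrand differs from
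\[
(\Id-\Theta\otimes\Theta)\nabla_x\psi+\tilde A\nabla_\theta\psi-(\tr\tilde A)\,\psi\,\Theta
\]
by at most
\[
C\|\psi\|_{C^1}\big(|\Theta-\nu|(1+|B|+|\tilde A|)+|B-\tilde A|\big).
\]
By \eqref{e1}, \eqref{e2} and \eqref{apriori}, this error has integral $O(\ve)$. Letting $\ve\to0$ gives \eqref{oriented}.
\end{proof}

For Claim (IV) we identify $(n-1)$-currents in $\R^n$ with vector measures. Then an integer rectifiable current is a measure $k\,\bn'\,\Ha\res R'$, where $R'$ is countably rectifiable with unit normal $\bn'$ and $k$ is integer-valued. We use two classical results.
\begin{itemize}
\item Slicing \cite[\S28]{Si}: if $T$ is integer rectifiable with finite mass and no boundary, and $f$ is Lipschitz, then the masses of $\pt(T\res\{f>s\})$ have integral $\int|\nabla^\tau f|\dd|T|$ over $s\in\R$.
\item The Federer--Fleming theorem \cite[Thm.~27.3]{Si}: a weak limit of integer rectifiable currents with bounded masses and bounded boundary masses is integer rectifiable.
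\end{itemize}

\begin{proof}[Proof of Claim (IV)]
\textbf{Step 1. Cutting along the director.}
For $e\in\mathbb S^{n-1}$ and $s\in(0,1)$, consider the cap $\mathcal C=\{\theta\in\mathbb S^{n-1}:\theta\cdot e>s\}$ and the currents
\[
T_\ve^{e,s}=\nu\,\Ha\res(\pt E\cap\{\Theta\cdot e>s\}).
\]
The current $\nu\,\Ha\res\pt E$ has no boundary. By slicing, the mass of $\pt T_\ve^{e,s}$ has integral over $s$ at most $\int|B|\dd\Ha\le C$. By Fatou's lemma, for each $e$ and a.e.\ $s$ these boundary masses are bounded along a subsequence.

For all but countably many $s$ we also have $V(\{\theta\cdot e=s\})=0$. For such $s$, since $\int|\Theta-\nu|\to0$, the currents $T_\ve^{e,s}$ converge to the vector measure $\tau_{\mathcal C}$ given by
\[
\int X\cdot\mathrm d\tau_{\mathcal C}=\int_{\R^n\times\mathcal C}X(x)\cdot\theta\dd V .
\]
So for each $e$ and a.e.\ $s$, the measure $\tau_{\mathcal C}$ is an integer rectifiable current. We fix a countable family of caps with this property that forms a base of the topology of $\mathbb S^{n-1}$.

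\textbf{Step 2. Rectifiability and integrality.}
Disintegrate $V=\mu\otimes V_x$, with probability measures $V_x$ on the sphere. Then $\tau_{\mathcal C}=(\int_{\mathcal C}\theta\dd V_x)\,\mu$, so $V_x(\mathcal C)\,\mu\le s^{-1}|\tau_{\mathcal C}|$. The caps cover the sphere. It follows that $\mu=N_0\Ha\res R$ for a countably rectifiable set $R$ and a positive function $N_0$. Let $\bn$ be a unit normal of $R$.

Approximate tangent planes of rectifiable sets agree a.e.\ on their intersection. Therefore, for $\mu$-a.e.\ $x$ and every cap of the family,
\begin{equation}\label{integer}
N_0(x)\int_{\mathcal C}\theta\dd V_x\in\mathbb Z\,\bn(x).
\end{equation}
If $V_x(\mathcal C)>0$, the left side is a nonzero vector in the convex cone generated by $\mathcal C$. Then $\mathcal C$ contains $\bn(x)$ or $-\bn(x)$. Since the caps form a base, $V_x$ is supported on these two points. No cap contains both, so \eqref{integer} shows that $N_\pm=N_0V_x(\{\pm\bn\})$ are integers.

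\textbf{Step 3. Evenness.}
For $X\in C^1_c(\R^n;\R^n)$,
\[
\int_R(N_+-N_-)\,X\cdot\bn\dd\Ha=\lim_{\ve\to0}\int_{\pt E}X\cdot\nu\dd\Ha=\lim_{\ve\to0}\int_E\operatorname{div}X\dd x=0,
\]
because $|E|\to0$. Thus $N_+=N_-$, and we call this common value $N$.
\end{proof}

\begin{proof}[Proof of Claim (V)]
Let $\bn$ be a smooth unit normal of $\Sigma$, with shape operator $\bS$ and $H=\tr\bS$. Put
\[
j(x,t)=\det(\Id+t\bS(x))=1+Ht+O(t^2).
\]
For $|\lambda|\le\frac12$ and small $\ve$, set
\[
h_\pm=\pm\ve(1+\lambda)+\tfrac12\ve^2H,\qquad E=\{x+t\bn(x):x\in\Sigma,\ h_-(x)<t<h_+(x)\}.
\]
Then $|E|=\ve M(1+\lambda)+O(\ve^3)$, uniformly in $\lambda$. By continuity we can choose $\lambda=O(\ve^2)$ such that $|E|=\ve M$. Writing $j_\pm=j(x,h_\pm(x))$, we find
\[
m_\pm:=\pm\frac1{j_\pm}\int_0^{h_\pm}j\dd t=\pm\big(h_\pm-\tfrac12Hh_\pm^2\big)+O(\ve^3)=\ve+O(\ve^3).
\]

Consider the normal line through $x+h_\pm\bn$, oriented by $\pm\bn$. The normalized Jacobian along it is
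\[
\frac{j(x,h_\pm\pm t)}{j_\pm}=\det(\Id+tA_\pm),\qquad A_\pm=\pm\bS(\Id+h_\pm\bS)^{-1}.
\]
Define $b_\pm=O(\ve)$ by $\int_0^{b_\pm}\det(\Id+tA_\pm)\dd t=m_\pm$, and let
\[
F=\{x+(h_\pm\pm t)\bn:x\in\Sigma,\ 0<t<b_\pm(x)\},
\]
with both signs included. For small $\ve$ we have $(E,F)\in\mathscr A_\ve$, and both densities converge to $2\Ha\res\Sigma$.

Transport each half of $E$ along the normal lines to the adjacent layer of $F$. By the expansion in Lemma \ref{oned},
\[
W_1(E,F)\le\sum_\pm\int_\Sigma j_\pm\big(m_\pm^2+q(A_\pm)m_\pm^4\big)\dd\Ha+O(\ve^6).
\]
Since $|\nabla h_\pm|=O(\ve^2)$, we have $P(E)=\sum_\pm\int_\Sigma j_\pm\dd\Ha+O(\ve^4)$. Also $|E|=\sum_\pm\int_\Sigma j_\pm m_\pm\dd\Ha$. With $z_\pm=m_\pm/\ve=1+O(\ve^2)$, we conclude that
\[
\G_\ve[E,F]\le\sum_\pm\int_\Sigma j_\pm\Big[\frac{(z_\pm-1)^2}{\ve^2}+z_\pm^4q(A_\pm)\Big]\dd\Ha+O(\ve^2).
\]
The right side tends to $2\int_\Sigma q(\bS)\dd\Ha$.
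\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{i. Compactness and lower bound.}
By Claims (I) and (IV), the densities converge to $\mu=2N\Ha\res R$. Define
\[
\bS(x)=\tfrac12\big(\hat A(x,\bn)-\hat A(x,-\bn)\big).
\]
If $\psi$ is even in $\theta$, then $\nabla_\theta\psi$ is odd, and \eqref{oriented} becomes \eqref{curv}. Hence $\mu\in\mathscr A_0$. Since $q$ is convex and even, Claim (II) gives
\[
\G_0[\mu]\le\int q(\hat A)\dd V\le L .
\]

\textbf{ii. Upper bound.}
Approximate $\Sigma$ in $C^2$ by smooth embedded hypersurfaces. Replace each component by $N$ nearby parallel copies, and dilate slightly so that the total area is $M/2$. This produces uniformly bounded smooth hypersurfaces $\Sigma_k$ with $2\Ha\res\Sigma_k\to\mu$ and $\G_0[2\Ha\res\Sigma_k]\to\G_0[\mu]$. Claim (V) and a diagonal argument give pairs converging to $\mu$ with $\limsup\G_\ve\le\G_0[\mu]$. The opposite inequality is part (i).
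\end{proof}

\section{Optimal shape in three dimensions}\label{sec:opt}

We now minimize over all of $\mathscr A_\ve$, without confining the bilayer to a container.

\begin{theorem}\label{sphere}
Let $n=3$. Then $\inf_{\mathscr A_\ve}\G_\ve\to20\pi/3$ as $\ve\to0$. Suppose that $(E_\ve,F_\ve)\in\mathscr A_\ve$ and $\G_\ve[E_\ve,F_\ve]\to20\pi/3$. Then, after translations and along a subsequence, both densities converge weakly-$*$ to $2\mathcal H^2\res\pt B_r$, where $8\pi r^2=M$.
\end{theorem}

We first show that the interface cannot spread out. Let $\eta_k=\eta(\cdot-k)$, $k\in\mathbb Z^n$, be a smooth nonnegative partition of unity with $\eta$ supported in the ball $B_n(0)$.

\begin{lemma}\label{spread}
In the setting of Section \ref{sec:plan}, put $\omega_k=\Ha(\pt E\cap B_n(k))$. For every $\mathcal J\subset\mathbb Z^n$,
\[
\sum_{k\in\mathcal J}\int_{\pt E}\eta_k\dd\Ha\le C\sup_{k\in\mathcal J}\omega_k^{1/(n-1)}+C\ve .
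\]
\end{lemma}

\begin{proof}
Write $x=(x',x_n)$. Let $f\in L^1(\R^{n-1})$ be the density of the image of $\eta_k\Theta_n\nu_n\Ha\res\pt E$ under $x\mapsto x'$. For $\zeta\in C^1_c(\R^{n-1})$ and $j<n$, Lemma \ref{ibp} with $g=\zeta(x')\eta_k\Theta_n$ gives
\[
\int f\,\pt_j\zeta\dd x'=-\int_{\pt E}\zeta\,(\nu_n\nabla_j^\tau-\nu_j\nabla_n^\tau)(\eta_k\Theta_n)\dd\Ha .
\]
So the total variation of $f$ is at most $C\int_{\pt E\cap B_n(k)}(1+|B|)\dd\Ha$. Also, $f$ vanishes outside a set of measure at most $\omega_k$. The H\"older and Sobolev inequalities yield
\[
\int_{\pt E}\eta_k\Theta_n\nu_n\dd\Ha=\int f\dd x'\le C\omega_k^{1/(n-1)}\int_{\pt E\cap B_n(k)}(1+|B|)\dd\Ha .
\]
The same holds in each coordinate direction. We sum over the directions and over $k\in\mathcal J$. The balls have bounded overlap, $\int(1+|B|)\le C$, and $\int|1-\Theta\cdot\nu|\le C\ve$. The lemma follows.
\end{proof}

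We also need Simon's monotonicity formula \cite{Si93}, in the version for integral $2$-varifolds in \cite[Appendix~A]{KS}. Let $\mu\in\mathscr A_0$ and $n=3$. Let the inner radius in that formula tend to zero and the outer radius tend to infinity, which is allowed because $\mu$ is finite. Then, for $\mu$-a.e.\ $x_0$,
\begin{equation}\label{simon}
2\pi N(x_0)+\int\Big(\frac{H(x)}4-\frac{\bn(x)\cdot(x-x_0)}{|x-x_0|^2}\Big)^2\dd\mu(x)=\frac1{16}\int H^2\dd\mu .
\end{equation}
Since $\bS$ has rank at most two, $|\bS|^2\ge H^2/2$. Therefore
\begin{equation}\label{will}
\G_0[\mu]\ge\frac5{24}\int H^2\dd\mu\ge\frac5{24}\cdot32\pi=\frac{20\pi}3\qquad\text{for }0\ne\mu\in\mathscr A_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sphere}]
A round sphere with $N=1$ has energy $2\cdot4\pi(1-\frac16)=20\pi/3$. By Theorem \ref{main}(ii), $\limsup_{\ve\to0}\inf\G_\ve\le20\pi/3$. Take any sequence of admissible pairs whose energies converge to some $L\le20\pi/3$. It suffices to show that $L=20\pi/3$ and that a subsequence converges as stated. We make the polyhedral reduction of Section \ref{sec:plan}.

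\textbf{Step 1. No loss of mass.}
Since $P(E_\ve)\to M$, Lemma \ref{spread} with $\mathcal J=\mathbb Z^3$ shows that $\sup_k\omega_k$ stays bounded away from zero. After translations we therefore obtain a limit $\mu\ne0$. By \eqref{will} and Theorem \ref{main}(i), $L=\G_0[\mu]=20\pi/3$.

Suppose that $\mu(\R^3)<M$. Choose $R_\ve\to\infty$ so slowly that $\mathcal H^2(\pt E_\ve\cap B_{R_\ve})\to\mu(\R^3)$. Apply Lemma \ref{spread} with $\mathcal J=\{k:|k|>R_\ve-3\}$. We find points $k_\ve$ with $|k_\ve|\to\infty$ such that the translates $E_\ve-k_\ve$ have a second nonzero limit $\mu'\in\mathscr A_0$.

In \eqref{dual} take the test field $Y(x,\theta)+Y'(x-k_\ve,\theta)$. The two summands have disjoint supports for small $\ve$. Let $\ve\to0$ and take the supremum over $Y$ and $Y'$. This gives $L\ge\G_0[\mu]+\G_0[\mu']\ge40\pi/3$, a contradiction. Hence $\mu(\R^3)=M$.

\textbf{Step 2. Rigidity.}
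Equality holds in \eqref{will}, so $\int H^2\dd\mu=32\pi$. By \eqref{simon}, $N=1$ a.e.\ and
\begin{equation}\label{rigid}
H(x)\,|x-x_0|^2=4\,\bn(x)\cdot(x-x_0)\qquad\text{for $\mu\otimes\mu$-a.e. }(x,x_0).
\end{equation}
Fix a point $x$ with $H(x)\ne0$ for which \eqref{rigid} holds for a.e.\ $x_0$. Then $\mu$ is concentrated on the sphere with centre $x-2\bn(x)/H(x)$ and radius $r=2/|H(x)|$. So $\bn$ is a.e.\ normal to this sphere, and \eqref{rigid} gives $|H|=2/r$ a.e. It follows that $32\pi=4M/r^2$, that is, $M=8\pi r^2$. Since $N=1$, the measure $\mu$ is twice the area measure of the whole sphere.
\end{proof}

\section{Conclusion and discussions}\label{sec:concl}

We have shown that the Peletier--R\"oger energy produces curvature varifolds of even multiplicity in every dimension, and that its $\Gamma$-limit at closed $C^2$ hypersurfaces is \eqref{G0} (Theorem \ref{main}). In three dimensions this derives the Canham--Helfrich energy, with a specific ratio of its two moduli, from a model that has no bending term. It also identifies the round vesicle as the optimal shape (Theorem \ref{sphere}).

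Two questions are not addressed here. The compactness statement and the lower bound cover all limits, but we construct recovery sequences only for $C^2$ hypersurfaces with multiplicity. We do not determine which singular elements of $\mathscr A_0$ are limits of configurations with bounded energy, or whether the $\Gamma$-limit equals $\G_0$ at those limits. The proof also relies on transport rays, so it does not apply as it stands when $W_1$ is replaced by a transport cost of higher exponent.

\appendix
\numberwithin{theorem}{section}
\section{Calculation of the cost along a ray}

The following lemma extends the corresponding calculations of \cite{PR,LPR} to any number of principal curvatures.

\begin{lemma}\label{oned}
Let $A$ be symmetric and $a,b>0$. Suppose that $\Id+tA$ is positive definite for $-a<t<b$, and that $J(t)=\det(\Id+tA)$ satisfies $\int_{-a}^0J\dd t=\int_0^bJ\dd t=m$. Then
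\[
\int_{-a}^b|t|J\dd t=m^2+q(A)m^4+\mathcal R,\qquad\mathcal R\ge0 .
\]
If in addition $|A|\max(a,b)\le\frac12$, then $\mathcal R\le C(n)|A|^4m^6$.
\end{lemma}

\begin{proof}
Let $t(s)$, $|s|<m$, be the inverse of $s(t)=\int_0^tJ$. Then
\[
\int_{-a}^b|t|J\dd t=\int_0^m\big(t(s)-t(-s)\big)\dd s .
\]
Let $\lambda_i$ be the eigenvalues of $A$ and put $H_k=\sum_i\big(\lambda_i/(1+t\lambda_i)\big)^k$. We have
\[
\frac{\mathrm dJ}{\mathrm dt}=H_1J,\qquad\frac{\mathrm dH_k}{\mathrm dt}=-kH_{k+1},\qquad\frac{\mathrm d}{\mathrm ds}=\frac1J\frac{\mathrm d}{\mathrm dt}.
\]
Successive differentiation gives
\begin{align*}
t'&=J^{-1},\qquad t''=-H_1J^{-2},\qquad t'''=(2H_1^2+H_2)J^{-3},\\
t^{(4)}&=-(6H_1^3+7H_1H_2+2H_3)J^{-4},\\
t^{(5)}&=(24H_1^4+46H_1^2H_2+22H_1H_3+7H_2^2+6H_4)J^{-5}.
\end{align*}
Since $H_3^2\le H_2H_4$, we have $22|H_1H_3|\le21H_1^2H_2+6H_4$. Hence $t^{(5)}\ge0$. Also $t'''(0)=12q(A)$. By Taylor's formula, for some $\xi\in(0,s)$,
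\[
t(s)-t(-s)=2s+4q(A)s^3+\frac{t^{(5)}(\xi)+t^{(5)}(-\xi)}{120}\,s^5 .
\]
Integration over $(0,m)$ proves the first assertion. If $|A|\max(a,b)\le\frac12$, then $t^{(5)}\le C(n)|A|^4$, which proves the second.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AST} G. Anzellotti, R. Serapioni and I. Tamanini, Curvatures, functionals, currents, Indiana Univ. Math. J. 39 (1990), 617--669.
\bibitem{BM} G. Bellettini and L. Mugnai, Approximation of the Helfrich's functional via diffuse interfaces, arXiv:0910.5645.
\bibitem{CFM} L. A. Caffarelli, M. Feldman and R. J. McCann, Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs, J. Amer. Math. Soc. 15 (2002), 1--26.
\bibitem{CG} J. Candau-Tilh and M. Goldman, Existence and stability results for an isoperimetric problem with a non-local interaction of Wasserstein type, ESAIM Control Optim. Calc. Var. 28 (2022).
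\bibitem{canham} P. B. Canham, The minimum energy of bending as a possible explanation of the biconcave shape of the human red blood cell, J. Theor. Biol. 26 (1970), 61--81.
\bibitem{EG} L. C. Evans and W. Gangbo, Differential equations methods for the Monge--Kantorovich mass transfer problem, Mem. Amer. Math. Soc. 137 (1999).
\bibitem{helfrich} W. Helfrich, Elastic properties of lipid bilayers: theory and possible experiments, Z. Naturforsch. C 28 (1973), 693--703.
\bibitem{Hu} J. E. Hutchinson, Second fundamental form for varifolds and the existence of surfaces minimising curvature, Indiana Univ. Math. J. 35 (1986), 45--71.
\bibitem{KS} E. Kuwert and R. Sch\"atzle, Removability of point singularities of Willmore surfaces, Ann. of Math. 160 (2004), 315--357.
\bibitem{LPR} L. Lussardi, M. A. Peletier and M. R\"oger, Variational analysis of a mesoscale model for bilayer membranes, J. Fixed Point Theory Appl. 15 (2014), 217--240.
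\bibitem{LR} L. Lussardi and M. R\"oger, Gamma convergence of a family of surface--director bending energies with small tilt, Arch. Ration. Mech. Anal. 219 (2016), 985--1016.
\bibitem{Ma} F. Maggi, Sets of Finite Perimeter and Geometric Variational Problems, Cambridge University Press, 2012.
\bibitem{NTV} M. Novack, I. Topaloglu and R. Venkatraman, Least Wasserstein distance between disjoint shapes with perimeter regularization, J. Funct. Anal. 284 (2023).
\bibitem{PR} M. A. Peletier and M. R\"oger, Partial localization, lipid bilayers, and the elastica functional, Arch. Ration. Mech. Anal. 193 (2009), 475--537.
\bibitem{RS} M. R\"oger and R. Sch\"atzle, On a modified conjecture of De Giorgi, Math. Z. 254 (2006), 675--714.
\bibitem{Si} L. Simon, Lectures on Geometric Measure Theory, Australian National University, 1983.
\bibitem{Si93} L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. 1 (1993), 281--326.
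\bibitem{St} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.
\bibitem{Vi} C. Villani, Topics in Optimal Transportation, American Mathematical Society, 2003.
\bibitem{W} D. Wu, B. Shi, Y. Han, P. Zhang, A. Majumdar and L. Zhang, A diffuse-interface Landau-de Gennes model for free-boundary problems in the theory of nematic liquid crystals, arXiv:2407.21437.
\end{thebibliography}

\end{document}
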